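\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[margin=0.97in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\ep}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}

\allowdisplaybreaks
\numberwithin{equation}{section}

\begin{document}
\title[Critical Keller--Segel flow]{The blow-up rate of the Keller--Segel flow\\ with critical mass in a bounded domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the rate of infinite-time blow-up for the fully parabolic Keller--Segel system
\[
u_t=\Delta u-\nabla\cdot(u\nabla v),\qquad \tau v_t=\Delta v-v+u,
\]
with Neumann conditions in a smooth bounded planar domain, at the critical mass $4\pi$. Every solution which concentrates on the positively curved part of the boundary does so at a single point $q$, and $t^{-1}\log\|u(t)\|_{L^\infty}\to2\gamma(q)$. Here $\gamma(q)>0$ is the first eigenvalue of an explicit Schr\"odinger operator built from the Green function, and it does not depend on $\tau>0$. In a domain with positive boundary curvature this covers all unbounded solutions. No symmetry or closeness assumption is made on the data. We also find the profile of the mass left outside the bubble. The proof combines a blow-up analysis of time slices with an energy estimate on exponentially short time intervals.
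\end{abstract}

\maketitle

\section{Introduction}
Let $\Omega\subset\R^2$ be a bounded domain with smooth boundary and let $\tau>0$. We denote by $\nu$ the outer normal and by $\kappa$ the curvature of $\partial\Omega$, which is positive for a disc. This paper deals with the Keller--Segel system
\begin{equation}\label{KS}
\left\{\begin{aligned}
&u_t=\Delta u-\nabla\cdot(u\nabla v),\qquad \tau v_t=\Delta v-v+u&&\text{in }\Omega,\\
&\partial_\nu u=\partial_\nu v=0&&\text{on }\partial\Omega,
\end{aligned}\right.
\end{equation}
with non-negative initial data $u_0\in C(\overline\Omega)$, $v_0\in W^{1,\infty}(\Omega)$.

The system was proposed in \cite{KS} to describe the aggregation of cells, of density $u$, attracted by a chemical $v$ which they secrete. It preserves the mass $\int_\Omega u$, and it is a gradient flow of the free energy
\[
F(u,v)=\int_\Omega u\log u-\int_\Omega uv+\frac12\int_\Omega\big(|\nabla v|^2+v^2\big).
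\]
The role of the mass is explained by the Moser--Trudinger inequality of Chang and Yang \cite{CY},
\begin{equation}\label{MT}
\log\int_\Omega e^v\le\frac1{8\pi}\int_\Omega|\nabla v|^2+\frac1{|\Omega|}\int_\Omega v+C,\qquad v\in H^1(\Omega).
\end{equation}
In the subcritical case $\int_\Omega u_0<4\pi$, the energy is coercive and all solutions are global and bounded \cite{NSY,Biler,GZ}. In the supercritical case the energy has no lower bound, and unbounded solutions were found in \cite{HV,HW}; see \cite{FL} for a recent account. Throughout the paper we consider the critical case
\begin{equation}\label{mass}
\int_\Omega u_0=4\pi,
\end{equation}
in which the energy is bounded below, but the whole mass can collapse to a boundary point as $t\to\infty$. Our purpose is to find how fast this happens.

\medskip

The rate of collapse at critical mass has been studied mainly for parabolic-elliptic models in which the bubble is an interior one and has mass $8\pi$. For radial solutions in a disc, with a Dirichlet condition for $v$, Kavallaris and Souplet \cite{KaS} obtained sharp asymptotics, with $\log\|u(t)\|_{L^\infty}$ of order $\sqrt t$. In the plane, solutions with finite second moment blow up in infinite time \cite{BCM}. Solutions with $\|u(t)\|_{L^\infty}$ of order $\log t$ were constructed in \cite{GM,DDDMW}, and a universal description of the dynamics was recently given by Buseghin and Collot \cite{BC}. For the fully parabolic system in the plane, Hosono \cite{Ho} proved global existence for general data of mass $8\pi$.

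For the Neumann problem, Senba and Suzuki \cite{SS2} showed in the parabolic-elliptic case that a boundary collapse formed in infinite time has mass $4\pi$. Very recently, Choi and Seo \cite{CS} proved that, for the J\"ager--Luckhaus model in a disc, infinite-time blow-up with concentration at the boundary is generic at this mass. To our knowledge, the rate of such a boundary collapse has not been determined, either for \eqref{KS} or for its parabolic-elliptic simplifications.

Our starting point is the method used by Fei, Jevnikar and Moon \cite{FJM} for a critical sinh-Gordon flow, which builds on the work of Ding, Jost, Li and Wang \cite{DJLW}. They select time slices with small dissipation and show that these consist of one bubble and of a non-concentrating part, which solves an equation weighted by the Green function. This identifies the energy level of blow-up. We apply the same decomposition to \eqref{KS}. Here the non-concentrating part has vanishing mass and solves a linear equation, and it turns out to determine both the excess of energy over the blow-up level and the size of the bubble.

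\medskip

We need some notation. Let $G$ be the Neumann Green function of $1-\Delta$, and let
\[
R(q)=\lim_{x\to q}\Big(G(x,q)+\frac1\pi\log|x-q|\Big),\qquad q\in\partial\Omega,
\]
be the boundary Robin function. We write $R'$ for its derivative in arc length and $G_q=G(\cdot,q)$. Set
\begin{equation}\label{gamma}
\mathcal W_q=4\pi^2|\nabla G_q|^2+2\pi G_q,\qquad
\gamma(q)=\inf\Big\{\int_\Omega\big(|\nabla y|^2+\mathcal W_q\,y^2\big):\ y\in H^1(\Omega),\ \int_\Omega y^2=1\Big\}.
\end{equation}
Then $\gamma(q)\ge2\pi\min G>0$, and the infimum is attained by a unique positive function $y_q$. Let $\phi_q$ be the multiple of $y_qe^{2\pi G_q}$ with integral one. Finally, the \emph{concentration set} of a solution is
\[
\omega=\big\{q\in\partial\Omega:\ u(t_n)\rightharpoonup4\pi\delta_q\text{ for some }t_n\to\infty\big\}.
\]
As a preliminary step we check that, under \eqref{mass}, all solutions are global and the unbounded ones have $\omega\ne\emptyset$. The main result is the following.

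\begin{thm}\label{rate}
Let $(u,v)$ be an unbounded solution of \eqref{KS} satisfying \eqref{mass}, and suppose that $\kappa>0$ on $\omega$. Then $\omega$ consists of one point $q$, $R'(q)=0$, and
\[
\lim_{t\to\infty}\frac1t\log\|u(t)\|_{L^\infty(\Omega)}=2\gamma(q).
\]
\end{thm}

If $\kappa>0$ on $\partial\Omega$, the theorem applies to every unbounded solution of critical mass, and there is an open set of such solutions (Remark \ref{exist}). In a disc, $\gamma$ is constant, so all of them grow with the same exponent, for every $\tau>0$. Our second result describes the solution inside and outside the bubble.

\begin{thm}\label{profile}
Under the same assumptions there are $\hat p(t)\in\partial\Omega$ with $\hat p(t)\to q$, and positive functions $\lambda(t)$ and $m(t)$, both of the form $e^{-(\gamma(q)+o(1))t}$, such that, as $t\to\infty$,
\[
u(x,t)-\frac{8\lambda(t)^2}{(\lambda(t)^2+|x-\hat p(t)|^2)^2}\to0\ \text{ in }L^1(\Omega),
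\qquad
\frac{u(\cdot,t)}{m(t)}\to\phi_q\ \text{ in }C_{\rm loc}(\overline\Omega\setminus\{q\}).
\]
\end{thm}

Let us outline the proofs. At times when the dissipation is $o(1/|\log\lambda|)$, a Pohozaev identity shows that a bubble of size $\lambda$ leaves a mass close to $4\pi\kappa\lambda$ outside (Proposition \ref{static}). This mass drifts into the bubble in the potential $4\pi G_q$, and it is absorbed at the rate $\gamma(q)$. The mass emitted by the bubble is only of order $\lambda^2$. This explains the exponent.

The difficulty lies in the remaining times. The energy stored in the position of the bubble and in $v$ is not known to be exponentially small, and a sudden release of it could inflate the bubble. We exclude this in Proposition \ref{slow}. Since $\tau>0$, a moving bubble has to drag its potential, and it meets a logarithmically large friction. The logarithm compensates for the number of dyadic time scales between $1$ and $\lambda$, so that a discrete Gronwall argument closes. Every time is therefore preceded by a time of small dissipation at which the excess energy is almost as large. Together with a barrier for the outer mass (Proposition \ref{tail}), this gives a bound for the excess energy with a sharp constant, and both bounds for $\lambda$ follow from it.

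Several ingredients come from earlier work. We use the symmetrization of Senba and Suzuki \cite{SS1}, the optimal choice of bubble parameters of Bahri and Coron \cite{BaC}, and the logarithmic test function of Moser \cite{Mo}. Estimates relating the gradient of an energy to the scale of a bubble were developed in \cite{MRS}, and the refined analysis of boundary bubbles for steady states can be found in \cite{AHW}. Logarithmic friction is a familiar feature of Ginzburg--Landau vortices, see \cite{SaS}.

\begin{remark}
We do not determine the subexponential factor in the rate, and we do not treat concentration at points where $\kappa\le0$. The assumption $\tau>0$ is used in Lemma \ref{friction}, so the parabolic-elliptic system is not covered.
\end{remark}

The paper is organized as follows. Section 2 contains global existence and the expansion of the energy near a bubble. In Section 3 we carry out the blow-up analysis. In Section 4 we estimate the excess energy at all times and prove Theorems \ref{rate} and \ref{profile}.

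\section{Global existence and the energy of a bubble}

In this section we collect the basic properties of the flow and of the boundary bubbles. Integrals are over $\Omega$ unless indicated otherwise, and balls are understood to be intersected with $\Omega$. We write $\|\cdot\|_s$ for the norm of $L^s(\Omega)$ and $\|\cdot\|$ for that of $H^1(\Omega)$.

\subsection{Preliminaries and global existence}
Let $A=1-\Delta$ with the Neumann condition, and let $\G=A^{-1}$. We recall that $c\le G(x,y)\le C(1+|\log|x-y||)$ and $|\nabla_xG(x,y)|\le C/|x-y|$. For a pair $(u,v)$ with $u>0$, $\int u=4\pi$ and $\partial_\nu v=0$, set
\[
\xi=\log u-v,\qquad\psi=v-\G u,\qquad D=\int u|\nabla\xi|^2+\frac1\tau\|A\psi\|_2^2,
\]
\[
\mu_v=\frac{4\pi e^v}{\int e^v},\qquad J(v)=\frac12\|v\|^2-4\pi\log\Big(\frac1{4\pi}\int e^v\Big),\qquad H(u|\mu)=\int u\log\frac u\mu .
\]
Then $\|\psi\|_{H^2}\le C\sqrt D$ and, with $F_0(u)=F(u,\G u)$,
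\begin{equation}\label{split}
F(u,v)=J(v)+H(u|\mu_v)=F_0(u)+\tfrac12\|\psi\|^2 .
\end{equation}
By \eqref{MT}, $J$ is bounded below. If $u$ and $\mu$ have the same mass, then $H(u|\mu)\ge0$, and Young's inequality gives, for a function $\varphi$ and a set $S$,
\begin{equation}\label{young}
\int u\varphi\le H(u|\mu)+\int(e^\varphi-1)\mu,\qquad
\Big(\int_Su\Big)\Big(\log\frac{\int_Su}{\int_S\mu}-1\Big)\le H(u|\mu).
\end{equation}

By the standard local theory (see \cite{NSY,GZ}), \eqref{KS} has a unique solution. It is smooth and positive for $t>0$, and it can be continued as long as $u$ stays bounded. Since $u_t=\nabla\cdot(u\nabla\xi)$ and $\tau v_t=-A\psi$, we have
\begin{equation}\label{diss}
\frac{dF}{dt}=-D,\qquad d(u(t),u(s))+\|v(t)-v(s)\|_2\le C\int_s^t\sqrt D\quad(s\le t).
\end{equation}
Here $d(u,u')=\sup\{\int(u-u')\varphi:\|\nabla\varphi\|_\infty\le1\}$, which metrizes the weak convergence of measures of mass $4\pi$ on $\overline\Omega$.

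\begin{lemma}\label{par-reg}
For every $M>0$ there is $\ep_1>0$ with the following property. Let $x\in\overline\Omega$, let $r$ be small, and suppose that
\[
\|\nabla v(s)\|_{L^2(B_{2r}(x))}\le M,\qquad\int_{B_{2r}(x)}u(s)\le\ep\le\ep_1\qquad\text{for } t-4r^2\le s\le t.
\]
Then $r^2u\le C\ep$ and $r^k|\nabla^kv|\le C_k$, $k\ge1$, on $B_r(x)\times[t-r^2,t]$.
\end{lemma}
\begin{proof}
Suppose that $u\le4\rho^{-2}$ on a backward subcylinder of radius $\rho$. The local gradient estimate for the second equation gives $|\nabla v|\le C/\rho$ on the cylinder of radius $\rho/2$. After rescaling, the first equation is a linear equation in divergence form with bounded drift. The local boundedness estimate then gives $u\le C_1\ep\rho^{-2}$ at the vertex, and Schauder estimates bound the higher derivatives.

It is thus enough to prove that $\delta^2u\le4$, where $\delta(y,s)=\min\{2r-|y-x|,(s-t+4r^2)^{1/2}\}$. If this fails, we apply the above at a maximum point of $\delta^2u$, with $\rho=u^{-1/2}<\delta/2$. We get $1\le C_1\ep$, which is false for small $\ep_1$.
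\end{proof}

We fix concentric discs $B'\Subset B\Subset\Omega$ and $\chi_0\in C_c^\infty(B')$ with $\int\chi_0^2=1$. The mass away from the boundary will be measured by
\[
a(t)=\exp\int\chi_0^2\log u(t).
\]
By Jensen's inequality, $a(t)\le C\int_{B'}u(t)$.

\begin{lemma}\label{global}
The solution is global, $\int_0^\infty D\,dt<\infty$, and there is $\Lambda>0$ such that
\begin{equation}\label{harnack}
a(s)\le e^{\Lambda(t-s)}a(t)\qquad\text{for }0<s\le t.
\end{equation}
If $\inf_{t\ge1}\int_{B'}u(t)>0$, then $u$ is bounded.
\end{lemma}
\begin{proof}
By \eqref{split} and \eqref{diss}, the quantities $J(v)$, $H(u|\mu_v)$ and $\int_0^tD$ are bounded. So is $\|v\|_1$, by the second equation. We claim that
\begin{equation}\label{interior}
\|v(t)\|_{H^1(B')}\le C.
\end{equation}
Suppose first that $\int_Be^v\ge\frac12\int e^v$. We apply Moser's inequality $\log\int e^\varphi\le\frac1{16\pi}\|\nabla\varphi\|_2^2+C$, valid in $H^1_0(\Omega)$, to a cut-off of $v$. Interpolating $\|v\|_2$ between $\|v\|_1$ and $\|v\|$, we get $\log\int e^v\le\frac3{32\pi}\|v\|^2+C$. Hence $J(v)\ge\frac18\|v\|^2-C$.

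In the opposite case write $v=v_1+v_2$, where $v_2$ is the $H^1$-orthogonal projection of $v$ on $H_0^1(B)$. Then $\int e^v\le2\int e^{v_1}$, so $J(v)\ge J(v_1)+\frac12\|v_2\|^2-C$ and $\|v_2\|\le C$. Since $\Delta v_1=v_1$ in $B$ and $\|v_1\|_1\le C$, \eqref{interior} follows in both cases.

Now \eqref{harnack} is a consequence of
\[
\frac d{dt}\int\chi_0^2\log u=\int\Big(\chi_0^2|\nabla\xi|^2+\chi_0\nabla\xi\cdot(\chi_0\nabla v-2\nabla\chi_0)\Big)\ge-\frac14\int|\chi_0\nabla v-2\nabla\chi_0|^2\ge-\Lambda .
\]
Taking $\varphi=\mathbf 1_{B'}\log\int e^v$ in \eqref{young} and using \eqref{interior}, we get $(\int_{B'}u)\log\int e^v\le C$. Thus a positive lower bound for $\int_{B'}u$ gives a bound for $\int e^v$, and hence for $\|v\|$. It also gives a bound for $\int u\log u$, because $F$ is bounded above and $2uv\le u\log u+e^{2v}$. Then $u$ is bounded by Lemma \ref{par-reg}. By \eqref{harnack}, such a lower bound holds up to any finite time.
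\end{proof}

\subsection{Boundary bubbles}
Let $\Gamma$ be a component of $\partial\Omega$, and let $\widehat\Omega\supset\Omega$ be the domain bounded by $\Gamma$ in the Riemann sphere. Fix a conformal map $\Psi$ of $\widehat\Omega$ onto the unit disc. For $p\in\Gamma$ and $0<\lambda\le1$ set
\[
\Psi_p=\frac{2i}{|\Psi'(p)|}\,\frac{\Psi(p)-\Psi}{\Psi(p)+\Psi},\qquad
U_{\lambda,p}=\frac{8\lambda^2|\Psi_p'|^2}{(\lambda^2+|\Psi_p|^2)^2},\qquad P_{\lambda,p}=\G U_{\lambda,p}.
\]
The coordinate $z=z_1+iz_2=\Psi_p$ takes values in the upper half-plane, with $\Psi_p(p)=0$ and $|\Psi_p'(p)|=1$. We orient $\Gamma$ by increasing $z_1$. Explicitly,
\begin{equation}\label{explicit}
\frac{U_{\lambda,p}}{8\lambda^2}=\frac{|\Psi'(p)|^2|\Psi'|^2}{\big(|\Psi-\Psi(p)|^2+\frac14\lambda^2|\Psi'(p)|^2|\Psi+\Psi(p)|^2\big)^2}\asymp(\lambda+|x-p|)^{-4}.
\end{equation}
We often omit the indices. The metric $U|dx|^2$ makes $\widehat\Omega$ a hemisphere of area $4\pi$. Hence $-\Delta\log U=U$, $\partial_\nu\log U=-2\kappa$ on $\Gamma$, and $\int U=4\pi+O(\lambda^2)$.

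Write $P=\log(U/8\lambda^2)+Q_{\lambda,p}$. Then $(1-\Delta)Q=-\log(U/8\lambda^2)$ and $\partial_\nu Q=2\kappa$ on $\Gamma$, while on the other components $\partial_\nu Q$ depends smoothly on $(\lambda^2,p)$. By $W^{2,4}$ and $W^{2,4/3}$ estimates, $Q_{\lambda,p}$ depends continuously on $(\lambda,p)\in[0,1]\times\Gamma$ in $C^{1,1/2}(\overline\Omega)$, and $\|Q_{\lambda,p}-Q_{0,p}\|_\infty\le C\lambda^{3/2}$. Letting $\lambda\to0$, we find
\begin{equation}\label{green}
4\pi G_p=-4\log|\Psi_p|+2\log|\Psi_p'|+Q_{0,p}.
\end{equation}
By \eqref{explicit} and the symmetry of $G$, the function $Q_{0,p}(x)$ is symmetric on $\Gamma\times\Gamma$. Therefore $R$ is of class $C^1$ and
\begin{equation}\label{gradQ}
Q_{0,p}(p)=4\pi R(p),\qquad\nabla_zQ_{0,p}(p)=\big(2\pi R'(p),-2\kappa(p)\big).
\end{equation}

Let $\overline w$ be the mean of $w\in H^1(\Omega)$ with respect to $U\,dx$, and let $\tilde w=w-\overline w$. We extend $w$ to $\widehat\Omega$ by a fixed extension operator and apply the Moser--Trudinger inequality on the hemisphere. Together with $|\int Uw|\le\|P\|\|w\|$, this gives
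\begin{equation}\label{MTU}
\int Ue^{b|\tilde w|/\|w\|}\le C_b\quad(b>0),\qquad|\overline w|\le C(1+|\log\lambda|)^{1/2}\|w\| .
\end{equation}
If $v=P+w$ with $\|w\|\le1$, then $\mu_v\le CUe^{\tilde w}$ by Jensen's inequality. So H\"older's inequality yields
\begin{equation}\label{moments}
\|\mu_v\|_2\le C/\lambda,\qquad\int|x-p|^\sigma\mu_v\le C_\sigma\lambda^\sigma\quad(0<\sigma<2).
\end{equation}
In particular, the parameters of two such decompositions of the same $v$ satisfy $\lambda'\asymp\lambda$ and $|p'-p|\le C\lambda$. We define
\[
L(p)=4\pi\log8-4\pi-8\pi^2R(p),\qquad\varrho(v)=\inf_{\lambda,p}\big(\lambda+\|v-P_{\lambda,p}\|\big).
\]

\begin{lemma}\label{energy}
There is $\varrho_0>0$ such that every $v$ with $\varrho(v)\le\varrho_0$ can be written as $P_{\lambda,p}+w$, where $\lambda+\|w\|\le C\varrho(v)$ and
\[
L(p)+8\pi\kappa(p)\lambda-C\lambda^{3/2}+\tfrac18\|w\|^2\le J(v)\le L(p)+C\lambda+C\|J'(v)\|_{(H^1)^*}^2 .
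\]
\end{lemma}
\begin{proof}
\textbf{Step 1. The energy of $P$.} On the half-plane, the integrals of $1$, $z_1$, $z_2$ and $\log(1+|z|^2/\lambda^2)$ against $8\lambda^2(\lambda^2+|z|^2)^{-2}$ are $4\pi$, $0$, $4\pi\lambda$ and $4\pi$. Moreover $\partial_{z_2}\log|\Psi_p'|=\kappa(p)$ at $p$. By \eqref{gradQ} and Taylor expansion,
\[
\|P\|^2=\int UP=-16\pi\log\lambda-8\pi+16\pi^2R(p)+O(\lambda^{3/2}),\qquad
\frac1{4\pi}\int e^P=\frac{e^{4\pi R(p)}}{8\lambda^2}\big(1-2\kappa(p)\lambda+O(\lambda^{3/2})\big).
\]
Hence $J(P)=L(p)+8\pi\kappa(p)\lambda+O(\lambda^{3/2})$.

\textbf{Step 2. Choice of the parameters.} Let $(\lambda,p)$ minimize $\|v-P_{\lambda,p}\|$. A minimum exists because $\|P\|\to\infty$ as $\lambda\to0$, and $\lambda+\|w\|\le C\varrho(v)$ by \eqref{moments}. Thus $\int w\,\partial_\lambda U=\int w\,\partial_pU=0$. With $y=z/\lambda$, \eqref{explicit} gives
\[
\lambda\partial_\lambda\log U=2\,\frac{|y|^2-1}{|y|^2+1},\qquad\lambda\partial_p\log U=\frac{4y_1}{1+|y|^2}+O(\lambda).
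\]
The first Neumann eigenvalues of the hemisphere are $0,1,3$, and the two functions of $y$ above span the eigenspace of $1$. As $\lambda\to0$, the set $\widehat\Omega\setminus\Omega$ shrinks to a point of the hemisphere. By \eqref{MTU}, any weak limit of $\tilde w/\|w\|$ is then orthogonal to the first two eigenspaces, and its Dirichlet integral is at most one. By Rellich's theorem, $\int U\tilde w^2\le(\frac13+o(1))\|w\|^2$.

\textbf{Step 3. Convexity.} Let $j(s)=J(P+sw)$ for $0\le s\le1$. By \eqref{MTU}, $\mu_{P+sw}/U-1$ is small in $L^2(U\,dx)$ when $\varrho_0$ is small. Hence
\[
j''(s)\ge\|w\|^2-\int\mu_{P+sw}\tilde w^2\ge\tfrac12\|w\|^2 .
\]
Since $|\mu_P-U|\le C(\lambda+|x-p|)U$, we also have $|j'(0)|=|\int(U-\mu_P)w|\le C\lambda\|w\|$. The two inequalities follow from Taylor's formula at $s=0$ and at $s=1$, respectively.
\end{proof}

\section{Blow-up analysis}

We first study pairs $(u,v)$ with small dissipation, without using the evolution. We then apply the result to time slices of an unbounded solution.

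\subsection{Sequences with small dissipation}
In this subsection all pairs are smooth, with $u>0$, $\int u=4\pi$ and $\partial_\nu v=0$.

\begin{lemma}\label{ell-reg}
There is $\ep_0>0$ such that, if $D\le\ep_0$, $r\le1$ and $\int_{B_{2r}(x)}u\le\ep\le\ep_0$, then
\[
r\|u\|_{L^2(B_r(x))}\le C\big(\ep+r\sqrt{\ep D}\big).
\]
\end{lemma}
\begin{proof}
Let $\chi$ be a cut-off function between the two balls. We use $\nabla u=u\nabla(\G u+\psi+\xi)$, the embedding $W^{1,1}\subset L^2$, and $\chi(x)\le\chi(y)+C|x-y|/r$ to obtain
\[
\|\chi^2u\|_2\le C\iint\frac{(\chi u)(x)(\chi u)(y)}{|x-y|}\,dx\,dy+C\sqrt D\,\|\chi^2u\|_2+C\sqrt{\ep D}+\frac{C\ep}r .
\]
By the Hardy--Littlewood--Sobolev inequality, the double integral is at most $C\|\chi u\|_{4/3}^2\le C\ep\|\chi^2u\|_2$. So the first two terms can be absorbed.
\end{proof}

\begin{prop}\label{static}
Let $(u_n,v_n)$ satisfy $D_n\to0$ and $\|u_n\|_2\to\infty$. Up to a subsequence there are $\lambda_n\to0$, boundary points $p_n\to q$, and radii $\rho_n$ with $\lambda_n\ll\rho_n^2\le\lambda_n|\log\lambda_n|$, for which the following holds. Omit the index $n$ and set
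\[
O=\{x\in\Omega:|\Psi_p(x)|\ge\rho\},\qquad m_O=\int_Ou,\qquad\Theta=\sqrt{D|\log\lambda|}.
\]
\begin{itemize}
\item[(1)] $\|u-U_{\lambda,p}\|_1+\|\G u-P_{\lambda,p}\|\to0$ and $F(u,v)\to L(q)$.
\item[(2)] $\big|(1+o(1))m_O/\lambda-4\pi\kappa(q)\big|+|R'(q)|\le C\Theta+o(1)$. If $D_n=0$ for all $n$, then $\kappa(q)=0$.
\item[(3)] $F_0(u)-L(p)\le C(\lambda+m_O)+\int_Ou\log^+(u/U)\le C\lambda|\log\lambda|^2$.
\end{itemize}
\end{prop}
\begin{proof}
\textbf{Step 1. The bubble.} Choose $\sigma$ such that $\max_x\int_{B_\sigma(x)}u=\ep_0$. By Lemma \ref{ell-reg}, $\sigma\to0$. Rescale by $\sigma$ around a maximizing point. The rescaled densities are bounded in $L^2_{\rm loc}$ by the same lemma. The gradients of the rescaled functions $\G u$ are bounded in $L^1_{\rm loc}$, so these functions are bounded in $H^2_{\rm loc}$ up to additive constants. Since $\|u\nabla\xi\|_1+\|\nabla\psi\|_2\to0$, we obtain in the limit
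\[
-\Delta\tilde v=\tilde u,\qquad\nabla\tilde u=\tilde u\nabla\tilde v,\qquad\ep_0\le\int\tilde u\le4\pi,
\]
either in the plane, or in a half-plane with the Neumann condition. By \cite{CL}, every solution of $-\Delta\log\tilde u=\tilde u$ in $\R^2$ with finite mass has the form $8l^2(l^2+|y-y_0|^2)^{-2}$, and has mass $8\pi$. By reflection, the limit is half of such a function, and it carries all the mass. This gives $\lambda\asymp\sigma$ and $p$ with $\|u-U\|_1\to0$.

Let $z=\Psi_p$ and $r_k=2^k\lambda$. We divide $\Omega$ into $S_0=\{|z|<\lambda\}$ and the half annuli $S_k=\{r_{k-1}\le|z|<r_k\}$. When $r_k$ reaches a small fixed radius $r_*$, we let the last set $S_k$ be the rest of $\Omega$. Put $S_k^*=S_k\cup S_{k+1}$ and
\[
b_k=r_k\|u\|_{L^2(S_k)},\qquad c_k=r_k^{2/3}\|u-U\|_{L^{3/2}(S_k)},\qquad w=\G(u-U).
\]
Lemma \ref{ell-reg} gives $\sup_kb_k\le C$. Thus $\|u\|_2\le C/\lambda$ and, by interpolation, $\sup_kc_k\to0$. Splitting the Green representation into the neighbouring sets $S_j$ and the rest, we get
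\begin{equation}\label{gradw}
\sup_k\|\nabla w\|_{L^2(S_k)}\le C\sup_kc_k+C\|u-U\|_1\to0 .
\end{equation}
The inequality $\|\nabla\psi\|_s\le C\sqrt s\,\|\psi\|_{H^2}$ with $s=|\log\lambda|$ gives
\begin{equation}\label{gradpsi}
\|\nabla\psi\|_{L^2(S_k)}\le Cr_k\Theta .
\end{equation}

\textbf{Step 2. Decay in the neck.} Let $\theta=\sqrt D+1/|\log\lambda|$, let $\ell$ be the largest integer with $r_\ell^2\le\lambda/\theta$, and let $\rho=r_\ell$. Consider a weight $W\asymp U$, and suppose that the numbers $\eta_k=\|\nabla(v-\log W)\|_{L^2(S_k^*)}$, $k\le\ell+2$, tend to zero uniformly. Let $g=u/W$, let $g_k$ be its mean on $S_k$, and set
\[
T_k=r_k^{-1}\int_{S_k^*}|\nabla g|,\qquad\sigma_k=r_k^2\sqrt D/\lambda\le4^{k-\ell}.
\]
By the Sobolev--Poincar\'e inequality, $|g_{k+1}-g_k|+r_k^{-1}\|g-g_k\|_{L^2(S_k^*)}\le CT_k$. Since $\nabla g=g\nabla(v-\log W)+g\nabla\xi$, it follows that $T_k\le C\eta_k(g_k+T_k)+C\sigma_k(g_k+T_k)^{1/2}$. As $g_0\le C$ and $\sum\sigma_k\le C$, we conclude that, for $k\le\ell+2$,
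\begin{equation}\label{neck}
T_k\le C(\eta_k+\sigma_k)(1+g_k),\qquad g_k+4^kb_k\le C\exp\Big(C\sum_{j<k}\eta_j\Big).
\end{equation}
By \eqref{gradw} we may take $W=U$, which gives
\begin{equation}\label{rough}
b_k\le C2^{-7k/4},\qquad k\le\ell+2 .
\end{equation}

\textbf{Step 3. Pohozaev identities.} We work in the coordinate $z$. Let $\hat u=u/|\Psi_p'|^2$, extended evenly across the real axis, and write
\[
\G u=\mathcal N+2\log|\Psi_p'|+\widehat Q,\qquad\mathcal N(z)=-\frac1{2\pi}\int_{|z'|<r_*}\log|z-z'|\,\hat u(z')\,dz' .
\]
The function $\G u-\mathcal N$ satisfies the Neumann condition near $0$, and its Laplacian is bounded in $L^4$. Since $u\rightharpoonup4\pi\delta_q$, \eqref{green} shows that $\widehat Q\to Q_{0,q}$ in $C^1$ near $0$.

Let $\chi$ be a radial cut-off function between $|z|=\rho$ and $|z|=2\rho$, and let $Y=\chi z$ or $Y=\chi e_1$. Both fields are tangent to the real axis. Since $\xi+\psi=\log\hat u-\mathcal N-\widehat Q$, integration by parts on the half-plane gives
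\begin{equation}\label{poho}
\mathcal S(Y)+\int_{\R^2_+}\hat u\,Y\cdot\nabla\widehat Q=-\int_{\R^2_+}\hat u\,Y\cdot\nabla(\xi+\psi),
\end{equation}
where, after symmetrization and with integrals over the full disc $|z|<r_*$,
\[
\mathcal S(Y)=\frac12\int\hat u\operatorname{div}Y\,dz-\frac1{8\pi}\iint\frac{(Y(z)-Y(z'))\cdot(z-z')}{|z-z'|^2}\,\hat u(z)\hat u(z')\,dz\,dz' .
\]

Take $Y=\chi z$. The points in $|z|<\rho$ contribute exactly $m_O(4\pi-m_O)/2\pi$ to $\mathcal S(Y)$. The terms involving a point with $\rho\le|z|<4\rho$ are $O(b_{\ell+1}+b_{\ell+2})$. If $|z|<\rho$ and $|z'|\ge4\rho$, the kernel is at most $|z|/\rho$ in absolute value, so these pairs contribute $O(m_O\lambda/\rho)$ by \eqref{rough}. By \eqref{gradQ}, \eqref{rough} and dominated convergence, the second term in \eqref{poho} is $(-8\pi\kappa(q)+o(1))\lambda$. We bound the right-hand side by the Cauchy--Schwarz inequality and \eqref{gradpsi}, and obtain
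\begin{equation}\label{dilation}
\big|(2+o(1))m_O-8\pi\kappa(q)\lambda\big|\le o(\lambda)+C(b_{\ell+1}+b_{\ell+2})+C\Big(D\sum_{k\le\ell+1}r_k^2b_k\Big)^{1/2}+C\lambda\Theta .
\end{equation}
Since $\lambda^{-1}\le4^\ell\le\lambda^{-1}|\log\lambda|$, \eqref{rough} now gives $m_O\le C\lambda^{7/8}$.

For $Y=\chi e_1$ we have $|\mathcal S(Y)|\le Cm_O/\rho\to0$. The second term in \eqref{poho} tends to $8\pi^2R'(q)$, and the right-hand side is $O(\Theta)$. This proves the bound for $R'(q)$.

\textbf{Step 4. Sharp decay.} By Lemma \ref{ell-reg}, $b_k\le C\lambda^{7/16}$ for $k\ge\ell+2$. There are $O(|\log\lambda|)$ sets $S_k$, and $c_k\le C(b_k+4^{-k})$. With \eqref{rough}, this gives $\sum_k(1+k)c_k\to0$. Let $\overline G(x)$ be the mean of $G(x,\cdot)$ on $S_0$. The Sobolev--Poincar\'e inequality on the sets $S_j^*$ yields $\|G(x,\cdot)-\overline G(x)\|_{L^3(S_k)}\le C(1+k)r_k^{2/3}$. Hence
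\[
\|w\|_\infty\le C\lambda^2|\log\lambda|+C\sum_k(1+k)c_k\to0,\qquad\|w\|^2=\int w(u-U)\to0 .
\]
In particular $\mu:=\mu_{\G u}\asymp U$, and we may use $W=\mu$ in Step 2. Now $\eta_k\le Cr_k\Theta$ by \eqref{gradpsi}, so \eqref{neck} gives $g_k\le C$ and $b_k\le C4^{-k}$ for $k\le\ell+2$. Since $4^{-\ell}\le4\theta\lambda$, \eqref{dilation} gives the bound for $m_O$ in (2). If $D=0$, then $u=\mu$ and $m_O\le C\lambda^2/\rho^2=o(\lambda)$, so $\kappa(q)=0$.

\textbf{Step 5. The energy.} Let $g=u/\mu$. By \eqref{neck}, $\|g-g_0\|_{L^2(S_k)}\le Cr_k(r_k\Theta+\sigma_k)$ for $k\le\ell$. Therefore
\[
\int_{\Omega\setminus O}\mu(g-g_0)^2\le C\big(\lambda^2|\log\lambda|^2+D\rho^2\big)\le C\lambda .
\]
Since $\int_{\Omega\setminus O}\mu(g-1)=O(\lambda^{7/8})$, the same bound holds with $1$ in place of $g_0$. Using $g\log g-g+1\le(g-1)^2$ outside $O$, we get
\[
H(u|\mu)\le C(\lambda+m_O)+\int_Ou\log^+(u/U).
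\]
Next, $J'(\G u)\varphi=\int(u-\mu)\tilde\varphi$. By \eqref{MTU}, the part of this integral outside $O$ is at most $C\sqrt\lambda\,\|\varphi\|$. The same holds for the part in $O$, because interpolation between $L^1$ and $L^2$ gives $\|u+\mu\|_{L^{20/19}(O)}\le C\lambda^{11/16}$. The parameters given by Lemma \ref{energy} for $\G u$ differ from ours by $O(\lambda)$, so $|J(\G u)-L(p)|\le C\lambda$. With \eqref{split}, this is the first inequality in (3).

By (2), $m_O\le C\lambda|\log\lambda|^{1/2}$. Since $\int u^2/U\le C\lambda^{-4}$, Jensen's inequality gives
\[
\int_Ou\log^+(u/U)\le m_O\log\big(1+C\lambda^{-4}/m_O\big)\le C\lambda|\log\lambda|^2.
\]
This completes (3) and shows that $F(u,v)\to L(q)$.
\end{proof}

\subsection{Concentration and the excess energy}
From now on $(u,v)$ is an unbounded solution of \eqref{KS}, \eqref{mass}, and $F_\infty$ is the limit of its energy.

\begin{prop}\label{conc}
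The set $\omega$ is not empty. If $\kappa>0$ on $\omega$, then every weak limit of $u(t)$ as $t\to\infty$ is of the form $4\pi\delta_q$ with $q\in\omega$. Moreover $\omega$ is connected, $L=F_\infty$ and $R'=0$ on $\omega$, and $\varrho(\G u(t))\to0$.
\end{prop}
\begin{proof}
The set $\mathcal M$ of weak limits of $u(t)$ is compact and connected. By \eqref{diss}, each of its elements is the limit of a sequence $u(t_n)$ with $D(t_n)\to0$. If $\|u(t_n)\|_2$ is bounded, the limit is a smooth positive steady state. Otherwise, by Proposition \ref{static}, it is $4\pi\delta_q$ with $q\in\partial\Omega$ and $L(q)=F_\infty$.

If $\omega$ were empty, we would have $\liminf\int_{B'}u(t)>0$, and $u$ would be bounded by Lemma \ref{global}. Suppose now that $\kappa>0$ on $\omega$. By Proposition \ref{static}(2), steady states cannot accumulate at $4\pi\delta_q$ for $q\in\omega$. So these Dirac masses form an open and closed subset of $\mathcal M$, which must be all of $\mathcal M$.

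If $\omega$ is not a point, it is an arc or a closed curve on which $R$ is constant. If $\omega=\{q\}$, choose $t_n\to\infty$ with $t_nD(t_n)\to0$. In Proposition \ref{static} we then have $ce^{-\Lambda t_n}\le m_O\le\lambda^{1/2}$ by \eqref{harnack}. Hence $\Theta\to0$ and $R'(q)=0$.

Finally, $\liminf\varrho(\G u(t))=0$ by Proposition \ref{static}(1). If the limit does not exist, there are $t_n\to\infty$ at which $\varrho(\G u(t_n))$ equals a fixed small positive number. We may assume that $u(t_n)\rightharpoonup4\pi\delta_q$. Write $\G u(t_n)=P_{\lambda_n,p_n}+w_n$ as in Lemma \ref{energy}. Any limit of $P_{\lambda_n,p_n}$ differs from $4\pi G_q$ by an $H^1$ function, so $\lambda_n\to0$ and $p_n\to q$. Since $J(\G u(t_n))\le F(t_n)\to L(q)$, the lemma gives $\|w_n\|\to0$. This is a contradiction.
\end{proof}

\begin{remark}\label{exist}
Suppose that $\kappa>0$ on $\partial\Omega$. We check by a trapping argument that Theorem \ref{rate} is not vacuous. Decrease $\varrho_0$ so that the set $\{\varrho(v)\le\varrho_0\}$ contains no steady state and $J\ge\min L+c\varrho^2$ on it. This is possible by Proposition \ref{static}(2) and Lemma \ref{energy}. A solution with $\varrho(v_0)<\varrho_0$ and $F(u_0,v_0)<\min L+c\varrho_0^2$ cannot leave this set, so it is unbounded. These conditions are open among data of mass $4\pi$. They hold for $(\mu_P,P)$, with $P=P_{\lambda,p}$, if $p$ minimizes $L$ and $\lambda$ is small.
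\end{remark}

In the rest of the paper we assume that $\kappa>0$ on $\omega$. For large $t$, let $p(t)$ be the point of $\partial\Omega$ nearest to the barycentre of $u(t)$. It satisfies $|p(t)-p(s)|\le Cd(u(t),u(s))$. We define the \emph{excess energy} $E(t)=F_0(u(t))-L(p(t))$, so that
\begin{equation}\label{FE}
F=L(p)+E+\tfrac12\|\psi\|^2 .
\end{equation}
We write $\G u(t)=P_{\lambda(t),\hat p(t)}+w(t)$ as in Lemma \ref{energy}, and set $\mu(t)=\mu_{\G u(t)}$ and $H(t)=H(u(t)|\mu(t))$.

\begin{lemma}\label{coercive}
As $t\to\infty$, $E\to0$ and $\|\psi\|\to0$. There is $T_0$ such that, for $t\ge T_0$, $a(t)\le1/e$ and
\[
H\le(1+o(1))E,\qquad\lambda+\|w\|^2+|\hat p-p|+\int|x-p|\,u\le CE .
\]
\end{lemma}
\begin{proof}
As in the last proof, $\hat p$ and $p$ approach $\omega$ and $|\hat p-p|\to0$. By \eqref{young} and \eqref{moments}, $\int|x-\hat p|\,u\le H+C\lambda$. Hence $|\hat p-p|\le C(H+\lambda)$. Since $L'=0$ on $\omega$, it follows that $|L(\hat p)-L(p)|=o(H+\lambda)$. Now \eqref{split} and Lemma \ref{energy} give $E\ge(1-o(1))H+c\lambda+\frac18\|w\|^2$. The first assertion follows from \eqref{FE}, because $F-L(p)\to0$.
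\end{proof}

\section{Proof of Theorems \ref{rate} and \ref{profile}}

We shall compare $E$ with $a\log(1/a)$ at a first time of contact. This leads to the following notion. A sequence $(t_n,h_n)$ with $t_n\to\infty$ and $h_n\to0$ is called \emph{controlled} if
\begin{equation}\label{controlled}
E(t)\le h_ne^{2\Lambda(t_n-t)}\qquad\text{for }T_0\le t\le t_n .
\end{equation}
For such a sequence we write
\[
h=h_n,\qquad N=|\log h|,\qquad\ep=h/N .
\]
Since $E(T_0)>0$, we have $N=O(t_n)$. All estimates below hold for large $n$, with constants $C$ that do not depend on the sequence.

\subsection{Slow motion of the bubble}
For a time interval $I$, let $\diam_Iu=\sup_{t,t'\in I}d(u(t),u(t'))$. The next lemma improves \eqref{diss} by a logarithmic factor.

\begin{lemma}\label{friction}
Let $I\subset[T_0,\infty)$ be an interval of length $s$ with $\int_ID\le h^{-1/8}s$. Then
\[
\diam_Iu\le C\Big(\frac sN\int_ID\Big)^{1/2}+C\big(1+sh^{-1/2}\big)\sup_IE .
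\]
\end{lemma}
\begin{proof}
Divide $I$ into at most $1+sh^{-1/2}$ intervals $I'$ of equal length $s'\le h^{1/2}$. Those with $\int_{I'}D>h^{1/8}$ have total length at most $h^{1/4}s\le s/N$, so \eqref{diss} suffices for them. By the Cauchy--Schwarz inequality, it remains to show for each of the other intervals that
\[
\diam_{I'}u\le CX+C\sup_IE,\qquad X=\Big(\frac{s'}N\int_{I'}D\Big)^{1/2}.
\]

During $I'$, the point $p(t)$ stays within distance $Ch^{1/16}\sqrt{s'}$ of its initial position $p_0$. Let $z=\Psi_{p_0}$, $r_1=h^{1/20}\sqrt{s'}$ and $r_2=\sqrt{s'/N}$, so that $\log(r_2/r_1)\asymp N$. Take a smooth function $\chi$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$, and set
\[
\varphi=z_1\,\chi\Big(\frac{\log(|z|/r_1)}{\log(r_2/r_1)}\Big).
\]
Then $\partial_\nu\varphi=0$, $|\nabla\varphi|\le C$, $\|\varphi\|_2\le Cs'/N$ and $\|A\varphi\|_2\le C/\sqrt N$. Moreover
\[
\int u\varphi=\int v\,A\varphi-\int\varphi\,A\psi .
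\]
Let $t,t'\in I'$ be two times at which $D\le(N/s')\int_{I'}D$. By this identity and \eqref{diss}, we have $|\int(u(t)-u(t'))\varphi|\le CX$. Since $\varphi=z_1$ at $p(t)$ and at $p(t')$, Lemma \ref{coercive} gives
\[
d(u(t),u(t'))\le C|\varphi(p(t))-\varphi(p(t'))|+C\sup_IE\le CX+C\sup_IE .
\]
The remaining times in $I'$ have measure at most $s'/N$, and by \eqref{diss} they add at most $CX$ to the diameter.
\end{proof}

\begin{prop}\label{slow}
Let $(t_n,h_n)$ be controlled.
\begin{itemize}
\item[(1)] For $t,t'\in[t_n-4,t_n]$ with $|t-t'|\le hN$, and for every ball $B_r(x)$,
\[
|p(t)-p(t')|\le Ch,\qquad\|\nabla\psi(t)\|_{L^2(B_r(x))}\le C(r+\sqrt h).
\]
\item[(2)] There are times $t_n'\le t_n$ such that
\[
t_n-t_n'\to0,\qquad ND(t_n')\to0,\qquad E(t_n)\le E(t_n')+o(h).
\]
\end{itemize}
\end{prop}
\begin{proof}
Let $s_k=2^{-k}$. We consider the integers $k\ge0$ with $s_k\ge hN$; note that $k\le2N$. Define
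\[
W_k=\big[t_n-4-\sqrt{Ns_k},\,t_n\big],\qquad W_k'=\big[t_n-4-\tfrac9{10}\sqrt{Ns_k},\,t_n\big],\qquad\beta_k=\frac h{s_k}+\frac1{N^2},
\]
\[
\D_k=\beta_k+\sup\Big\{\frac1{s_k}\int_ID:\ I\subset W_k,\ |I|=s_k\Big\},\qquad\Sigma_k=\sum_{j\le k}\D_j .
\]
The left endpoint of $W_0$ tends to infinity. Hence $\D_0\to0$ and $\delta:=\sup_{W_0}|L'(p(t))|\to0$. Also $\sum_k\beta_k\le C/N$.

By \eqref{controlled}, $E\le Che^{2\Lambda\sqrt{Ns_k}}$ on $W_k$. Distinguishing the cases $s_k\le1/N$ and $s_k>1/N$, we see that
\begin{equation}\label{Ebeta}
\big(1+s_kh^{-1/2}\big)\sup_{W_k}E\le Cs_k\beta_k .
\end{equation}
We argue by induction on $k$, assuming that $\D_j\le1$ for $j\le k$. Since $\beta_j\le2/N$, Lemma \ref{friction} and \eqref{Ebeta} give
\begin{equation}\label{diam}
\diam_Iu\le Cs_j\sqrt{\D_j/N}\qquad\text{for }I\subset W_j,\ |I|\le2s_j,\ j\le k .
\end{equation}

\textbf{Step 1. The frequency components of $\psi$.} Let $\Pi_j$, $j\ge0$, be the spectral projection of $A$ on $[2^j,2^{j+1})$. Put $\psi_j=\Pi_j\psi$ and $\psi_{>k}=\sum_{j>k}\psi_j$. By Agmon's inequality $\|\nabla\varphi\|_\infty^2\le C\|\varphi\|_{H^1}\|\varphi\|_{H^3}$ and by duality,
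\begin{equation}\label{bernstein}
\|\nabla\psi_j\|_\infty\le C2^{j/2}\|\psi_j\|,\qquad\|\Pi_j\G(u-u')\|\le C2^{j/2}d(u,u').
\end{equation}
We have $\partial_t\psi_j+\tau^{-1}A\psi_j=-\partial_t\Pi_j\G u$. An integration by parts in Duhamel's formula gives
\begin{equation}\label{duhamel}
\big\|\psi_j(t)-e^{-(t-t')A/\tau}\psi_j(t')\big\|\le C2^{j/2}\diam_{[t',t]}u .
\end{equation}
For $j\ge k$ and $t\in W_k'$, we iterate \eqref{duhamel} backwards in $W_k$ with steps of length $s_k$. Each step contracts by the factor $e^{-1/\tau}$, and there are at least $c\sqrt{N/s_k}$ steps. Using \eqref{diam} and $\D_k\ge N^{-2}$, we obtain
\begin{equation}\label{psij}
\|\psi_j(t)\|\le C2^{j/2}s_k\sqrt{\D_k/N}+Ce^{-c\sqrt{N/s_k}}\le C2^{j/2}s_k\sqrt{\D_k/N}.
\end{equation}
The same argument at the earlier scales gives
\begin{equation}\label{psilow}
\|\psi_j(t)\|\le C\sqrt{s_j\D_j/N}\qquad\text{for }j\le k,\ t\in W_k' .
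\end{equation}

\textbf{Step 2. The energy balance at scale $s_k$.} Let $t\in W_{k+1}$. Then $[t-2s_k,t]\subset W_k'$, and there is $t'\in[t-2s_k,t-s_k]$ with $D(t')\le\D_k$. By \eqref{diam},
\[
|L(p(t))-L(p(t'))|\le C\delta s_k\sqrt{\D_k/N}.
\]
For $j\le k$, \eqref{duhamel} and \eqref{psilow} give $\|\psi_j(t)-\psi_j(t')\|\le Cs_k(Ns_j)^{-1/2}(\sqrt{\D_j}+\sqrt{\D_k})$. Hence
\[
\sum_{j\le k}\Big|\|\psi_j(t)\|^2-\|\psi_j(t')\|^2\Big|\le\frac{Cs_k}N\sum_{j\le k}\big(\D_j+\sqrt{\D_j\D_k}\big)\le Cs_k\Big(\frac{\Sigma_k}N+\sqrt{\frac{\Sigma_k\D_k}N}\Big).
\]
For the frequencies $2^k<2^j\le2^k\sqrt N$ we use \eqref{psij}, and for the higher ones we use $\|A\psi(t')\|_2^2\le\tau\D_k$. This yields
\[
\|\psi_{>k}(t')\|^2\le Cs_k\D_k/\sqrt N\le Cs_k\sqrt{\Sigma_k\D_k/N}.
\]
Inserting these bounds in \eqref{diss} and \eqref{FE}, we arrive at
\begin{equation}\label{balance}
\int_{t-s_k}^tD+\frac12\|\psi_{>k}(t)\|^2+E(t)\le E(t')+Cs_k\Big(\frac{\Sigma_k}N+\big(\delta+\sqrt{\Sigma_k}\big)\sqrt{\frac{\D_k}N}\Big).
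\end{equation}

\textbf{Step 3. Iteration over the scales.} By \eqref{Ebeta}, \eqref{balance} and Young's inequality,
\begin{equation}\label{recursion}
\D_{k+1}\le\frac12\D_k+C\beta_k+\frac CN\big(\delta^2+\Sigma_k\big).
\end{equation}
Summation gives
\[
\Sigma_{k+1}\le C\Big(\D_0+\delta^2+\frac1N\Big)+\frac CN\sum_{j\le k}\Sigma_j .
\]
Since $k\le2N$, the discrete Gronwall inequality shows that $\Sigma_{k+1}\le C(\D_0+\delta^2+1/N)=o(1)$. This closes the induction. Returning to \eqref{recursion}, we get, uniformly in $k$,
\[
\D_k\le C\big(s_k+h/s_k\big)+o(1/N).
\]

Now fix $K\ge1$ and choose $k$ with $KhN\le s_k<2KhN$. Then $N\D_k\le C/K+o(1)$, and the last term in \eqref{balance} is $o(h)$. Taking $t=t_n$ and letting $K\to\infty$ slowly with $n$, we obtain (2).

For (1), take $K=1$. The bound for $p$ is \eqref{diam}. By \eqref{balance}, $\|\psi_{>k}(t)\|^2\le Ch$, while \eqref{bernstein} and \eqref{psilow} give $\sum_{j\le k}\|\nabla\psi_j(t)\|_\infty\le C\sqrt{\Sigma_k}\le1$.
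\end{proof}

\subsection{The mass outside the bubble}

\begin{prop}\label{tail}
Let $(t_n,h_n)$ be controlled. Then, for $t\in[t_n-1,t_n]$ and $|x-p(t)|\ge Ch$,
\[
u(x,t)\le C\Big(\frac{h^2}{|x-p(t)|^4}+\frac\ep{|x-p(t)|}\Big).
\]
\end{prop}
\begin{proof}
On $[t_n-4,t_n]$ we have $E\le Ch$. By Lemma \ref{coercive}, the mass of $u$ outside $B_r(p(t))$ is at most $Ch/r$. If $r\ge N^{-3}$, the mass of $\mu$ there is at most $h^{5/4}$ by \eqref{moments}. The second inequality in \eqref{young} then shows that the mass of $u$ there is at most $C\ep$.

By Proposition \ref{slow}(1), $p$ moves by at most $C(h+r^2)$ in time $r^2$. Recall also that $v=P+w+\psi$ and $|\nabla P|\le C/|x-\hat p|$. So we can apply Lemma \ref{par-reg} on cylinders of radius comparable to $r=|x-p(t)|$, as soon as $r\ge Ch$. On $[t_n-2,t_n]$ this gives
\begin{equation}\label{first}
r^k|\nabla^kv|\le C_k,\qquad u\le Chr^{-3},\qquad\text{and}\quad u\le C\ep r^{-2}\ \text{ if }r\ge N^{-2}.
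\end{equation}
In particular $u\le C\ep r^{-7/2}$. It remains to consider small $r$.

We use the coordinate $z=\Psi_{p(t_n)}$. Averaging $z(p(t))$ over the preceding time interval of length $hN$, we get a real function $\zeta$ with $|\zeta(t)-z(p(t))|\le Ch$ and $|\zeta'|\le1$. From now on let $r=|z-\zeta(t)|$, and consider the region
\[
Kh\le r\le r_0,\qquad t_n-2\le t\le t_n,
\]
where $K$ is large and $r_0$ is small. Put $\vartheta=(h/r+r)^{1/2}$ and $f=v+4\log r$. By Lemma \ref{coercive} and Proposition \ref{slow}(1), the $L^2$ norm of $\nabla f$ on the ball of radius $cr$ around a point of the region is at most $C(h/r+r+\sqrt h)\le C\vartheta^2$. Interpolation with \eqref{first} gives
\[
r|\nabla f|+r^2|\nabla^2f|\le C\vartheta,
\]
with $C$ independent of $K$ and $r_0$.

The function $u$ is annihilated by the linear operator $\mathcal Pb=|\Psi_{p(t_n)}'|^{-2}b_t-\Delta_zb+\nabla_z\cdot(b\nabla_zv)$. Consider
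\[
b_1=\big(2-(Kh/r)^{1/8}\big)r^{-4},\qquad b_2=r^{-1}\big(r^2+t-t_n+2\big)^{-5/4},
\]
which satisfy the Neumann condition on the real axis. For $f=0$, the spatial part of $\mathcal P$ acts on radial functions as $-\mathcal L$, where $\mathcal L=\partial_r^2+5r^{-1}\partial_r$. We have $\mathcal Lr^{-\beta}=\beta(\beta-4)r^{-\beta-2}$. The quantity $-r\partial_rb_2/b_2$ increases with $r$ and lies in $[1,\frac72]$, so $\mathcal Lb_2\le-\frac74r^{-2}b_2$. At fixed $r$ we have $\partial_tb_2\ge-\frac54r^{-2}b_2$. Hence, for $K$ large and $r_0$ small,
\[
\mathcal Pb_1\ge\Big(\frac12(Kh/r)^{1/8}-C\vartheta\Big)r^{-6},\qquad\mathcal Pb_2\ge\frac14r^{-2}b_2\ge cr^{-3}.
\]
If $r\le h^{1/4}$, then $\vartheta\le2(h/r)^{1/8}$, so $\mathcal Pb_1\ge0$ for large $K$. If $r\ge h^{1/4}$, then $h^2r^{-6}=o(\ep r^{-3})$. Thus $h^2b_1+\ep b_2$ is a supersolution. By \eqref{first}, a fixed multiple of it dominates $u$ at $r=Kh$, at $r=r_0$ and at $t=t_n-2$. The comparison principle concludes the proof, since $b_2\le1/r$ for $t\ge t_n-1$.
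\end{proof}

Before passing to the limit, we record some facts about \eqref{gamma}. By \eqref{green}, $\mathcal W_q\asymp e^{2\pi G_q}\asymp|x-q|^{-2}$ uniformly in $q$. The form in \eqref{gamma} defines a self-adjoint operator $-\Delta+\mathcal W_q$ with compact resolvent, whose first eigenvalue is simple. A cut-off argument shows that functions vanishing near $q$ are dense in the form domain.

Clearly $\gamma(q)\le C$. Testing the equation of $y_q$ with $\min\{ky_q,1\}$ and letting $k\to\infty$, we get $\int\mathcal W_qy_q\le C$. So $\phi_q$ is well defined. Since $y_q$ is bounded in $H^1$ and $\|y_q\|_2=1$, Harnack's inequality gives $y_q\ge c$ on $B'$. Therefore
\[
c(q):=\exp\int\chi_0^2\log\phi_q
\]
has a positive lower bound independent of $q$.

\begin{prop}\label{limit}
Let $(t_n,h_n)$ be controlled. Up to a subsequence, $p(t_n)\to q\in\omega$, and there is $\alpha\ge0$ such that
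\begin{equation}\label{outer}
\ep^{-1}u(x,t_n+s)\to\alpha e^{-\gamma(q)s}\phi_q(x)\quad\text{locally uniformly on }(\overline\Omega\setminus\{q\})\times(-\infty,0].
\end{equation}
Moreover $E(t_n)\le(\alpha+o(1))h_n$.
\end{prop}
\begin{proof}
\textbf{Step 1. The outer profile.} For each $S\ge0$, the sequence $(t_n-S,h_ne^{2\Lambda S})$ is controlled. Also $v(t_n+s)\to V:=4\pi G_q$ smoothly away from $q$, by Lemma \ref{coercive} and \eqref{first}. By Proposition \ref{tail} and parabolic regularity, a subsequence of $\ep^{-1}u(\cdot,t_n+\cdot)$ converges to a solution of
\[
\partial_su_\infty=\Delta u_\infty-\nabla\cdot(u_\infty\nabla V),\qquad\partial_\nu u_\infty=0,\qquad0\le u_\infty\le Ce^{-2\Lambda s}|x-q|^{-1}.
\]
Since $\Delta V=V$ away from $q$, the function $y=u_\infty e^{-V/2}$ solves $\partial_sy=\Delta y-\mathcal W_qy$. It satisfies $y\le Ce^{-2\Lambda s}|x-q|$ and, by rescaled parabolic estimates, $|\nabla y|\le Ce^{-2\Lambda s}$. Thus $y$ belongs to the form domain, and we may test its equation with eigenfunctions.

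The component of $y$ in the eigenspace of an eigenvalue $\gamma_i$ is $e^{-\gamma_is}$ times a fixed function. It vanishes if $\gamma_i>2\Lambda$, so $y$ is a finite sum. As $s\to-\infty$, the term with the largest eigenvalue dominates, and so it is non-negative. Hence that eigenvalue is $\gamma(q)$, unless $y=0$. This proves \eqref{outer}.

\textbf{Step 2. The excess energy.} By Proposition \ref{slow}(2), it suffices to estimate $E$ at the times $t_n'$. We apply Proposition \ref{static} at these times and denote its parameters by $\lambda_*$ and $p_*$. Since $\|u-U\|_1\to0$ and $\int|x-p|\,u\le Ch$, we have $\lambda_*+|p_*-p|\le Ch$. Hence $|L(p_*)-L(p)|=o(h)$.

If $\lambda_*\le h^{3/2}$, then $E=o(h)$ by Proposition \ref{static}(3). So assume that $\lambda_*>h^{3/2}$. Then $\Theta\to0$, because $ND(t_n')\to0$. Since $\kappa(q)>0$, Proposition \ref{static}(2) gives $m_O\asymp\lambda_*$. As $\rho\ge h^{3/4}$, Proposition \ref{tail} applies on $O$, and
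\[
c\lambda_*\le m_O\le C\big(h^2/\rho^2+\ep\big)=o(h^2/\lambda_*)+C\ep .
\]
It follows that $\lambda_*=o(h)$.

It remains to estimate $\int_Ou\log^+(u/U)$. On $O$ we have
\[
u/U\le C\lambda_*^{-2}\big(h^2+\ep|x-p|^3\big).
\]
Hence the part where $|x-p|\le h^{1/3}$ contributes at most $C\lambda_*\log(Ch/\lambda_*)=o(h)$. Let $M$ be the mass of $u$ in $\{|x-p|>h^{1/3}\}$. By \eqref{outer} and Proposition \ref{tail}, $M/\ep\to\alpha$. Since $M\le m_O\le C\lambda_*$, this part contributes at most
\[
M\log^+\frac{C\ep}{M^2}\le M\log\frac C\ep+2M\log^+\frac\ep M=(\alpha+o(1))\,\ep N=(\alpha+o(1))h .
\]
The conclusion follows from Proposition \ref{static}(3).
\end{proof}

\subsection{The blow-up rate}

\begin{proof}[Proof of Theorems \ref{rate} and \ref{profile}]
\textbf{Step 1. A sharp bound for the excess energy.} We claim that
\begin{equation}\label{sharp}
\limsup_{t\to\infty}\frac{E(t)}{a(t)\log(1/a(t))}\le M_*:=\sup_{q\in\omega}\frac1{c(q)} .
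\end{equation}
Suppose that the left-hand side exceeds some $M>M_*$, and consider
\[
h^{(n)}(t)=Ma(t)\log\frac1{a(t)}+ne^{-2\Lambda t}.
\]
By \eqref{harnack}, $e^{-2\Lambda t}=o(a(t))$, and $h^{(n)}(s)\le e^{2\Lambda(t-s)}h^{(n)}(t)$ for $T_0\le s\le t$. So for large $n$ there is a first time $t_n>T_0$ with $E(t_n)=h^{(n)}(t_n)=:h_n$. We have $t_n\to\infty$, hence $h_n\to0$, and the sequence is controlled.

Since $h_n\ge a(t_n)$, we have $\ep\ge Ma(t_n)$. By \eqref{outer}, $a(t_n)/\ep\to\alpha c(q)$ along a subsequence, so $\alpha\le M_*/M<1$. On the other hand, Proposition \ref{limit} and $E(t_n)=h_n$ give $\alpha\ge1$. This contradiction proves \eqref{sharp}.

\medskip

\textbf{Step 2. Exponential decay.} By \eqref{sharp}, $E\le M'a\log(1/a)$ on $[T_0,\infty)$ for some $M'$. Hence every sequence $t_n\to\infty$ is controlled, with $h_n=M'a(t_n)\log(1/a(t_n))$. Now $\ep/a(t_n)\to M'$, so $\alpha=1/(M'c(q))$ in \eqref{outer}. Thus, up to a subsequence,
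\begin{equation}\label{ratio}
\frac{c(q)}{a(t_n)}\,u(\cdot,t_n)\to\phi_q\ \text{ in }C_{\rm loc}(\overline\Omega\setminus\{q\}),\qquad\frac{a(t_n)}{a(t_n-1)}\to e^{-\gamma(q)},
\end{equation}
for some $q\in\omega$. Since $\inf\gamma>0$, we get $E(t)\le Ce^{-c_0t}$ for some $c_0>0$.

\medskip

\textbf{Step 3. Uniqueness of the concentration point.} Let $Z=F-F_\infty+e^{-c_0t}$, so that $-Z'=D+c_0e^{-c_0t}$. When $p(t)\in\omega$, \eqref{FE} and $\|\psi\|^2\le\tau D$ give $Z\le-CZ'$. At these times
\[
|p'|\le C\sqrt D\le-C\big(\sqrt Z\big)' .
\]
So the length travelled by $p$ inside $\omega$ is finite. But $\omega$ is connected and is the limit set of $p$. If it had two points, $p$ would travel a fixed distance inside $\omega$ infinitely often. Hence $\omega=\{q\}$, and $R'(q)=0$ by Proposition \ref{conc}.

Set $m(t)=a(t)/c(q)$. By \eqref{ratio}, $u(\cdot,t)/m(t)\to\phi_q$ and $m(t)=e^{-(\gamma(q)+o(1))t}$.

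\medskip

\textbf{Step 4. The size of the bubble.} By \eqref{sharp} and Lemma \ref{coercive},
\[
\lambda\le Cm\log\frac1m,\qquad H\le(1+o(1))\,m\log\frac1m .
\]
Fix $\eta\in(0,1)$ and $\sigma\in(0,2)$, and choose a compact set $S\subset\overline\Omega\setminus\{q\}$ with $\int_S\phi_q=1-\eta$. Then $\int_Su=(1-\eta+o(1))m$, while $\int_S\mu\le C\lambda^\sigma$ by \eqref{moments}. The second inequality in \eqref{young} gives
\[
\sigma\log\frac1\lambda\le\Big(1+\frac1{1-\eta}+o(1)\Big)\log\frac1m .
\]
Letting $\eta\to0$ and $\sigma\to2$, we conclude that $\log\lambda/\log m\to1$. Thus $\lambda(t)=e^{-(\gamma(q)+o(1))t}$.

Since $H\to0$ and $\|w\|\to0$, Pinsker's inequality and \eqref{MTU} give $\|u-U_{\lambda,\hat p}\|_1\to0$. This completes the proof of Theorem \ref{profile}, and it shows that $\|u(t)\|_\infty\ge c\lambda(t)^{-2}$. Finally, $U\le C\lambda^{-2}$ and $|\nabla P|\le C/\lambda$. So Lemma \ref{par-reg} applies at every point of $\overline\Omega$ with $r=c\inf_{[t-1,t]}\lambda$, and gives
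\[
\|u(t)\|_\infty\le C\sup_{s\in[t-1,t]}\lambda(s)^{-2}.
\]
This proves Theorem \ref{rate}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AHW} M. Ahmedou, Z. Hu, H. Wang, \emph{A degree-counting formula for a Keller--Segel equation on a surface with boundary}, arXiv:2506.12783.

\bibitem{BaC} A. Bahri, J.-M. Coron, \emph{On a nonlinear elliptic equation involving the critical Sobolev exponent: the effect of the topology of the domain}, Comm. Pure Appl. Math. 41 (1988).

\bibitem{Biler} P. Biler, \emph{Local and global solvability of some parabolic systems modelling chemotaxis}, Adv. Math. Sci. Appl. 8 (1998).

\bibitem{BCM} A. Blanchet, J. A. Carrillo, N. Masmoudi, \emph{Infinite time aggregation for the critical Patlak--Keller--Segel model in $\R^2$}, Comm. Pure Appl. Math. 61 (2008).

\bibitem{BC} F. Buseghin, C. Collot, \emph{Determination of the long-time dynamics for the 2D Keller--Segel equation at critical mass}, arXiv:2606.20866.

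\bibitem{CY} S.-Y. A. Chang, P. C. Yang, \emph{Conformal deformation of metrics on $S^2$}, J. Differential Geom. 27 (1988).

\bibitem{CL} W. Chen, C. Li, \emph{Classification of solutions of some nonlinear elliptic equations}, Duke Math. J. 63 (1991).

\bibitem{CS} B. Choi, G. Seo, \emph{Generic singularity formation in two-dimensional Keller--Segel systems}, arXiv:2611.14237.

\bibitem{DDDMW} J. D\'avila, M. del Pino, J. Dolbeault, M. Musso, J. Wei, \emph{Existence and stability of infinite time blow-up in the Keller--Segel system}, Arch. Ration. Mech. Anal. 248 (2024).

\bibitem{DJLW} W. Ding, J. Jost, J. Li, G. Wang, \emph{The differential equation $\Delta u=8\pi-8\pi he^u$ on a compact Riemann surface}, Asian J. Math. 1 (1997).

\bibitem{FJM} Q. Fei, A. Jevnikar, S.-H. Moon, \emph{Critical sinh-Gordon flow with non-negative weight functions}, arXiv preprint, November 2025.

\bibitem{FL} M. Fuest, J. Lankeit, \emph{Corners and collapse: Some simple observations concerning critical masses and boundary blow-up in the fully parabolic Keller--Segel system}, arXiv:2305.18839.

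\bibitem{GZ} H. Gajewski, K. Zacharias, \emph{Global behaviour of a reaction-diffusion system modelling chemotaxis}, Math. Nachr. 195 (1998).

\bibitem{GM} T.-E. Ghoul, N. Masmoudi, \emph{Minimal mass blowup solutions for the Patlak--Keller--Segel equation}, Comm. Pure Appl. Math. 71 (2018).

\bibitem{HV} M. A. Herrero, J. J. L. Vel\'azquez, \emph{A blow-up mechanism for a chemotaxis model}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 24 (1997).

\bibitem{HW} D. Horstmann, G. Wang, \emph{Blow-up in a chemotaxis model without symmetry assumptions}, European J. Appl. Math. 12 (2001).

\bibitem{Ho} T. Hosono, \emph{Global existence for the fully parabolic Keller--Segel system with critical mass on the plane}, arXiv:2602.03768.

\bibitem{KaS} N. I. Kavallaris, Ph. Souplet, \emph{Grow-up rate and refined asymptotics for a two-dimensional Patlak--Keller--Segel model in a disk}, SIAM J. Math. Anal. 40 (2009).

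\bibitem{KS} E. F. Keller, L. A. Segel, \emph{Initiation of slime mold aggregation viewed as an instability}, J. Theoret. Biol. 26 (1970).

\bibitem{MRS} A. Malchiodi, M. Rupflin, B. Sharp, \emph{{\L}ojasiewicz inequalities near simple bubble trees}, arXiv:2007.07017.

\bibitem{Mo} J. Moser, \emph{A Harnack inequality for parabolic differential equations}, Comm. Pure Appl. Math. 17 (1964).

\bibitem{NSY} T. Nagai, T. Senba, K. Yoshida, \emph{Application of the Trudinger--Moser inequality to a parabolic system of chemotaxis}, Funkcial. Ekvac. 40 (1997).

\bibitem{SaS} E. Sandier, S. Serfaty, \emph{Gamma-convergence of gradient flows with applications to Ginzburg--Landau}, Comm. Pure Appl. Math. 57 (2004).

\bibitem{SS1} T. Senba, T. Suzuki, \emph{Chemotactic collapse in a parabolic-elliptic system of mathematical biology}, Adv. Differential Equations 6 (2001).

\bibitem{SS2} T. Senba, T. Suzuki, \emph{Time global solutions to a parabolic-elliptic system modelling chemotaxis}, Asymptot. Anal. 32 (2002).

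\end{thebibliography}
\end{document}
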